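\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\LIM}{LIM}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Co}{\mathcal C}
\newcommand{\Res}{\mathcal R}
\newcommand{\dd}{\mathsf d}

\begin{document}
\title[Carpets without Symmetry]{Self-Similar Diffusions and Inhomogeneous Heat Kernel Estimates on Sierpi\'nski Carpets without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

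\begin{abstract}
We construct a self-similar diffusion on every Sierpi\'nski carpet in $\R^d$ that is connected, non-diagonal and contains the edges of the cube. No symmetry is assumed. The Dirichlet form is self-similar, with unequal coefficients, for a high iterate of the defining system. With respect to the Hausdorff measure, its heat kernel satisfies sub-Gaussian upper and near-diagonal lower bounds with a spatially inhomogeneous scaling function. With respect to another self-similar measure, it satisfies the classical two-sided sub-Gaussian bounds. On carpets of dimension less than two we obtain a resistance form. We also give a planar carpet on which, for the Hausdorff measure, the inhomogeneity cannot be avoided.
\end{abstract}

\subjclass[2020]{Primary: 28A80; Secondary: 31E05, 35K08, 60J60.}
\keywords{Sierpi\'nski carpet, self-similar Dirichlet form, heat kernel, scaling function}
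\maketitle
\tableofcontents

\section{Background and Motivation}

On a self-similar set $K=\bigcup_iF_i(K)$, the role of the Dirichlet integral is played by a \emph{self-similar Dirichlet form}, that is, a strongly local regular Dirichlet form such that
\begin{equation}\label{ss0}
\E(f)=\sum_i s_i^{-1}\E(f\circ F_i)
\end{equation}
for some coefficients $s_i>0$. The existence of such a form is the first question of analysis on $K$, and Sierpi\'nski carpets are the basic infinitely ramified test case. Barlow and Bass constructed Brownian motion on carpets and estimated its heat kernel, first in the plane \cite{BB89,BB92} and then in all dimensions \cite{BB99}. Kusuoka and Zhou \cite{KZ} obtained a form satisfying \eqref{ss0} from graph approximations, and the two constructions were identified in \cite{BBKT}. Scale-invariant diffusions of a different kind on the standard carpets were found by Osada \cite{Os}.

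However, the carpets of Barlow and Bass are required to be invariant under \emph{all isometries of the cube}. This hypothesis enters at the central point, where reflections turn a crossing of a cell in one direction into a crossing in any other; see \cite{Ba13}. It has since been relaxed in several ways. Cao and Qiu \cite{CQ1} allowed the cells of a planar carpet to leave the grid, Cao, Qiu and Wang \cite{CQW} treated polygon carpets, and Kigami \cite{Ki23} verified his conductive homogeneity for sets with smaller or only local symmetries. All these results retain some symmetry. To our knowledge, the following question has remained open, even in the plane.

\medskip
\noindent\emph{Does a carpet that satisfies the other axioms of Barlow and Bass, but has no symmetry, carry a self-similar diffusion?}
\medskip

This paper gives a positive answer. Our starting point is an idea of Chang and Liu \cite{CL}. They show that self-similar coefficients need not be equal, as long as they satisfy an \emph{average condition}, which says that neighbouring cells receive comparable weights (compare \cite{Ki09}). Such coefficients define a position-dependent scaling
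\[t=W(x,r),\]
and resistance estimates give heat kernel bounds in this scaling. In \cite{CL} the idea is applied to forms on rotated triangles that were already known to exist. Here we use the freedom in the coefficients to \emph{create} a form.

Firstly, we prove that every sufficiently high iterate of the defining system admits coefficients $s_i$ for which \eqref{ss0} has a solution (Theorem \ref{main}). With respect to the Hausdorff measure, its heat kernel satisfies
\[
p_t(x,y)\le\frac{C}{V(x,W^{-1}(x,t))}\exp\Bigl\{-c\Bigl(\frac{W(x,|x-y|)}{t}\Bigr)^{\frac1{b-1}}\Bigr\}
\]
and the matching near-diagonal lower bound.

Secondly, we show that the dependence of $W$ on $x$ is necessary. On a certain planar carpet with its Hausdorff measure, no diffusion at all satisfies these bounds with $W$ independent of $x$ (Theorem \ref{neg}). A related obstruction to equal coefficients, on a symmetric fractal outside the class studied here, is due to Cao and Qiu \cite{CQ2}.

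The proof has three main ingredients.
\begin{itemize}
\item \textbf{A winding wire in place of reflections.} We concentrate the conductance near a periodic graph, each edge of which moves in all $d$ coordinate directions. A path following this graph has to cross cells in the direction of largest resistance.
\item \textbf{A Morrey-type inequality on good cells.} In high dimensions, functions of finite energy need not be continuous. They are nevertheless controlled on cells whose ancestors all have large conductance, and the paths avoiding these cells have small modulus.
\item \textbf{An average condition uniform in the iterate.} The constant in the average condition does not depend on the iterate. A high iterate therefore lets us absorb the error terms, with no loss from one scale to the next.
\end{itemize}

Several ideas come from earlier work. That detours can restore isotropy was observed for the standard carpet in \cite{BHHW}. Passing to an iterate and choosing the weights was used by Peirone \cite{Pe} on finitely ramified sets, and products of periodic weights on well separated scales were studied in \cite{BO}. The multiplicative inequalities follow \cite{KZ,Ki23}, and our use of discrete modulus is close to \cite{BK}. To pass from Poincar\'e and capacity inequalities to heat kernels we use the theorem of Eriksson-Bique \cite{EB}. We do not decide whether the passage to an iterate is necessary, and we make no uniqueness claim.

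\emph{Structure of the paper.} Section \ref{S2} introduces the conditions and states the results. Section \ref{S3} constructs the coefficients and proves the key resistance estimate. Section \ref{S4} builds the form and proves both theorems. The appendices contain two verifications of a standard type.

\smallskip
{\sc Notation.} We write $|\cdot|$ for the maximum norm on $\R^d$ and $e_1,\dots,e_d$ for the standard basis. Positive constants $c,C$ may change from line to line, and $f\asymp g$ stands for $cf\le g\le Cf$.

\section{Terminologies and Main Results}\label{S2}

\subsection{Conditions on carpets}

Fix integers $d\ge2$, $\ell\ge3$ and a set $S\subset\{0,\dots,\ell-1\}^d$. Let $K\subset[0,1]^d$ be the attractor of the maps $x\mapsto(x+i)/\ell$, $i\in S$. Put $S_0=\{0\}$ and $S_k=\ell S_{k-1}+S$. Points $z,z'\in\Z^d$ are \emph{neighbours}, written $z\sim z'$, if $z-z'=\pm e_j$ for some $j$. A \emph{path} is a finite sequence in which consecutive points are neighbours.

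\begin{definition}[Carpet]
We call $K$ a \emph{carpet} if the following conditions hold.
\begin{enumerate}
\item[(C1)] \emph{Connectedness.} Any two points of $S$ are joined by a path in $S$.
\item[(C2)] \emph{Non-diagonality.} There is $C_0$ such that, for every $k$, any $z,z'\in S_k$ with $|z-z'|=1$ are joined by a path in $S_k$ with at most $C_0$ steps.
\item[(C3)] \emph{Borders included.} $S$ contains every $i\in\{0,\dots,\ell-1\}^d$ that has at most one coordinate outside $\{0,\ell-1\}$.
\end{enumerate}
\end{definition}

These are the conditions of \cite{BB99,BBKT} with symmetry removed, non-diagonality being imposed at every level. The Hausdorff dimension of $K$ is $\alpha=\log\#S/\log\ell\in(1,d]$.

\begin{remark}\label{plane}
Let $d=2$ and assume (C3). If no $2\times2$ square meets $S$ in exactly two diagonal points, then the same is true of every $S_k$, by induction. Hence (C2) holds with $C_0=2$.
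\end{remark}

\begin{lemma}\label{qc}
Any $z,z'\in S_k$ are joined by a path in $S_k$ with at most $C|z-z'|$ steps, where $C$ is independent of $k$.
\end{lemma}

\begin{proof}
By (C3), $S_h$ contains $te_j$ for $0\le t<\ell^h$. Thus, if $w\sim w'$ in $S_{k-h}$, the segment from $\ell^hw$ to $\ell^hw'$ is a path in $S_k$. By (C1) and induction, each point of $S_h$ is joined to $0$ in at most $\ell^d(1+\dots+\ell^{h-1})$ steps. Given $z\neq z'$, take the least $h\ge0$ with $\ell^h\ge|z-z'|$. Write $z\in\ell^hw+S_h$ and $z'\in\ell^hw'+S_h$. Then $|w-w'|\le1$. We go from $z$ to $\ell^hw$, then to $\ell^hw'$ by (C2), and then to $z'$.
\end{proof}

We work with the $m$-th iterate of the system. Put
\[L=\ell^m,\qquad I=S_m,\qquad I_n=S_{mn},\]
so that $\#I=L^\alpha$. For $w\in I_n$, let $F_{n,w}(x)=(x+w)/L^n$ and $K_{n,w}=F_{n,w}(K)$. We abbreviate $F_i=F_{1,i}$, and we also refer to $w$ itself as a cell. The \emph{digits} of $z\in\Z^d$ are $z^{(t)}=\lfloor z/L^t\rfloor\bmod L$, taken coordinatewise. A \emph{tuple} is a function $a:I\to(0,\infty)$, and we write
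\[a_n(w)=\prod_{t=0}^{n-1}a(w^{(t)}).\]

\begin{definition}[Average condition, cf.\ \cite{CL}]
A tuple $a$ satisfies $(\mathrm{AV})$ if $a_n(w)\le Ca_n(w')$ for all $n$ and all neighbours $w,w'\in I_n$.
\end{definition}

By Lemma \ref{qc}, $(\mathrm{AV})$ gives $a_n(w)\asymp a_n(w')$ whenever $|w-w'|$ is bounded. Let $\pi$ be a tuple with sum $1$, and let $\mu_\pi$ be the associated self-similar measure. Its coordinate marginals have no atoms, so $\mu_\pi(K_{n,w})=\pi_n(w)$. If $\pi$ satisfies $(\mathrm{AV})$, it follows that
\begin{equation}\label{vol}
\mu_\pi(B(x,r))\asymp\pi_n(w)\qquad\text{for }x\in K_{n,w},\quad L^{-n-1}<r\le L^{-n}.
\end{equation}
In particular, $\mu_\pi$ is doubling.

\subsection{Conditions on Dirichlet forms}

Let $(X,\dd)$ be a metric space whose closed balls are compact, and let $\mu$ be a doubling Radon measure with full support. Put $V(x,r)=\mu(B(x,r))$. As in \cite{CL}, a \emph{scaling function} is a family of increasing homeomorphisms $W(x,\cdot)$ of $[0,\infty)$ such that, for some $0<\beta_*\le\beta^*$,
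\begin{equation}\label{sc}
c\Bigl(\frac Rr\Bigr)^{\beta_*}\le\frac{W(x,R)}{W(y,r)}\le C\Bigl(\frac Rr\Bigr)^{\beta^*}\qquad\text{whenever }0<r\le R,\quad\dd(x,y)\le R.
\end{equation}

Let $(\E,\F)$ be a strongly local regular Dirichlet form on $L^2(X,\mu)$, with energy measures $\Gamma(f)$ and semigroup $P_t$; see \cite{FOT}. We use the following conditions, in which $B=B(x,r)$ is an arbitrary ball, $f_B$ is the mean of $f$ on $B$, and $\Lambda>1$ is a constant.
\begin{itemize}
\item $(\mathrm{PI}^W)$: $\int_B|f-f_B|^2d\mu\le CW(x,r)\,\Gamma(f)(\Lambda B)$ for all $f\in\F$.
\item $(\mathrm{cap}^W)$: there is a continuous $\phi\in\F$ with $0\le\phi\le1$, $\phi=1$ on $B$, $\phi=0$ outside $\Lambda B$, and $\E(\phi)\le CV(x,r)/W(x,r)$.
\item $(\mathrm{UE}^W)$: there is a continuous heat kernel, and for some $b\ge2$,
\[p_t(x,y)\le\frac{C}{V(x,W^{-1}(x,t))}\exp\Bigl\{-c\Bigl(\frac{W(x,\dd(x,y))}t\Bigr)^{\frac1{b-1}}\Bigr\}\qquad(t>0,\ x,y\in X).\]
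\item $(\mathrm{NLE}^W)$: $p_t(x,y)\ge c/V(x,W^{-1}(x,t))$ whenever $W(x,\dd(x,y))\le ct$.
\end{itemize}

The next statement is \cite[Theorem 1.1]{EB} after a change of metric; see Appendix \ref{A}.

\begin{proposition}\label{crit}
For every scaling function $W$,
\[(\mathrm{PI}^W)+(\mathrm{cap}^W)\Leftrightarrow(\mathrm{UE}^W)+(\mathrm{NLE}^W).\]
If $W(x,r)\asymp r^\beta$ with $\beta\ge2$, the left side gives $(\mathrm{UE}^W)$ with $b=\beta$. Moreover, the equivalent conditions imply that, for some $\vartheta>0$ and all bounded $f$,
\begin{equation}\label{hol}
|P_tf(x)-P_tf(y)|\le C\bigl(W(x,\dd(x,y))/t\bigr)^\vartheta\|f\|_\infty .
\end{equation}
\end{proposition}

On a carpet, scaling functions are produced by the construction of \cite[Section 3]{CL}. Let $\psi$ be a tuple satisfying $(\mathrm{AV})$ and $\max\psi<1$. Let $\beta_*$ and $\beta^*$ be the least and the greatest value of $-\log_L\psi(i)$. For each $x\in K$, fix nested cells $K_{n,w_n}\ni x$ and put
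\[W_\psi(x,L^{-n})=\psi_n(w_n)\qquad(n\ge0).\]
Interpolate linearly, and put $W_\psi(x,r)=r^{\beta_*}$ for $r\ge1$. Then \eqref{sc} holds for $x=y$ because $\psi_n$ is a product, and for $x\ne y$ by $(\mathrm{AV})$.

\subsection{Heat kernel estimates on carpets}

Given a tuple $s$, we call a tuple $\pi$ with sum $1$ \emph{admissible} if it satisfies $(\mathrm{AV})$ and $\max_is(i)\pi(i)<1$.

\begin{theorem}\label{main}
Let $K$ be a carpet and $\theta\in(0,1)$. For every sufficiently large $m$, there exist a tuple $s\le L^{\alpha-2+\theta}$ satisfying $(\mathrm{AV})$, a dense subalgebra $\Co\ni1$ of $C(K)$, and a quadratic form $\E$ on $\Co$ with the following property.

For every admissible $\pi$, the form $(\E,\Co)$ is closable in $L^2(K,\mu_\pi)$. Its closure $(\E,\F)$ is a strongly local regular Dirichlet form,
\begin{equation}\label{ss}
f\circ F_i\in\F\quad\text{and}\quad\E(f)=\sum_{i\in I}s(i)^{-1}\E(f\circ F_i)\qquad\text{for all }f\in\F,
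\end{equation}
and $(\mathrm{UE}^W)$ and $(\mathrm{NLE}^W)$ hold with $W=W_{s\pi}$. Furthermore:
\begin{enumerate}
\item[i)] The constant tuple $\pi=L^{-\alpha}$, which gives the normalized Hausdorff measure, is admissible.
\item[ii)] The tuple $\pi$ proportional to $1/s$ is admissible. For this tuple there is $\beta\ge2$ such that
\[p_t(x,y)\asymp\frac1{V(x,t^{1/\beta})}\exp\Bigl\{-c_\pm\Bigl(\frac{|x-y|^\beta}t\Bigr)^{\frac1{\beta-1}}\Bigr\}\qquad(0<t\le1,\ x,y\in K),\]
with different constants $c_\pm$ in the two bounds.
\item[iii)] If $\alpha+\theta<2$, then $\max s<1$ and $\F=\Co$, and the effective resistance satisfies
\[\Res(x,y):=\sup\{|f(x)-f(y)|^2:\E(f)\le1\}\asymp W_s(x,|x-y|).\]
\end{enumerate}
\end{theorem}

For small $\theta$, part iii) covers every planar carpet other than the square. The proof of the theorem is organized as follows.
\begin{itemize}
\item For suitable conductances, the resistance across a cell and the modulus of long paths are controlled by the same exponential rate. See Proposition \ref{key}.
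\item The renormalized energies have a self-similar limit, whose domain separates points. See Subsection \ref{S41}.
\item The limit satisfies $(\mathrm{PI}^W)$ and $(\mathrm{cap}^W)$, so Proposition \ref{crit} applies. See Subsection \ref{S42}.
\end{itemize}

In general one cannot have the measure of i) together with the scaling of ii).

\begin{theorem}\label{neg}
Let $d=2$, $\ell=9$ and $S=\{i:\ i_2\text{ is even or }i_1\in\{0,8\}\}$. Then $K$ is a carpet. If $\mu$ is its Hausdorff measure, no strongly local regular Dirichlet form on $L^2(K,\mu)$ satisfies $(\mathrm{UE}^W)+(\mathrm{NLE}^W)$ with a scaling function independent of $x$.
\end{theorem}

\section{Constructing Self-Similar Coefficients via a Winding Wire}\label{S3}

Fix $\sigma\in(\alpha-1,\alpha]$, and fix $\tau\in(0,\frac12]$ with $\sigma(1-\tau)\ge\alpha-1$. \emph{In this section, constants depend only on $K$, $\sigma$ and $\tau$, and never on $m$.} We assume throughout that $m$ is sufficiently large.

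The goal is the following proposition. The tuple $\zeta$ is defined in Subsection \ref{S31}. The resistance $R_n$ and the modulus $M_n$ are defined in Subsection \ref{S32}.

\begin{proposition}[Matching resistance and modulus]\label{key}
For the tuple $\zeta$, there is $\rho\ge cL$ such that
\[R_n\asymp\rho^n\quad\text{and}\quad M_n\le C\rho^{-n}\qquad\text{for all }n\ge0.\]
\end{proposition}

\subsection{Preliminaries: the wire and the coefficients}\label{S31}

Let $o'=(\ell^2-1,\dots,\ell^2-1)$. For $1\le j\le d$, the segment from $o'$ to $o'+\ell^3e_j$ contains one edge of the cube
\[\{x:\ \ell^2+\ell\le x_j\le\ell^2+2\ell-1,\quad\ell^2-\ell\le x_k\le\ell^2-1\ \text{ for }k\ne j\}.\]
We replace this edge by a detour along other edges of the same cube. The detour decreases the coordinates $x_k$, $k\ne j$, one after another, then increases $x_j$, and then restores the $x_k$. By (C3), applied to each of three digits in base $\ell$, all lattice points of the resulting arc lie in $S_3+\ell^3\Z^d$.

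Let $A_j$ be this arc scaled by $\ell^{-3}$, and put
\[o=\ell^{-3}o',\qquad G=\bigcup_{j=1}^d(A_j+\Z^d).\]
The following facts are read off from the construction.
\begin{enumerate}
\item[(G1)] $G$ is an embedded copy of the lattice graph $\Z^d$. Its vertices are $o+\Z^d$, and its edges \emph{of type $j$} are the translates of $A_j$.
\item[(G2)] Along each edge, every coordinate varies by at least $2\ell^{-3}$.
\item[(G3)] A curve in $G$ along which $x_j$ varies by more than $2$ runs through an entire edge of type $j$.
\item[(G4)] $G\cap[0,1]^d$ is a polygonal star with centre $o$ and $2d$ \emph{arms}. Each arm is part of an edge and inherits its type. It meets the boundary of the cube only at its \emph{tip}, and does so perpendicularly. The two tips of type $j$ are interior points of opposite faces and differ by $e_j$.
\end{enumerate}
For (G3), note that deleting the open edges of type $j$ splits $G$ into layers. A layer together with the adjoining edges of type $j$ lies in a slab of width $2$.

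Define the \emph{wire}
\[T=\{i\in\{0,\dots,L-1\}^d:\ i/L\in G\}.\]
Each point of $T$ has the form $\ell^{m-3}z+te_j$ with $z\in S_3$ and $0\le t<\ell^{m-3}$, so $T\subset I$. By (G4), $\#T\le CL$, and any $i,i'\in T$ are joined in $T$ in at most $C|i-i'|$ steps. Let $b_j^-$ be the point of $T$ with $j$-th coordinate $0$, and let $b_j^+=b_j^-+(L-1)e_j\in T$.

For $i\in\{0,\dots,L-1\}^d$, put $D(i)=\dist(i,T)$ and
\begin{equation}\label{zeta}
\zeta(i)=\max\bigl\{(1+D(i))^{-2d-2},\ L^{-\sigma}\bigr\}.
\end{equation}
The products $\zeta_n(z)$ are then defined for all $z\in\Z^d$ and are $L^n\Z^d$-periodic.

\begin{lemma}[Properties of the coefficients]\label{coef}
\leavevmode
\begin{enumerate}
\item $\zeta_n(z)\le C\zeta_n(z')$ for all $n$ and all neighbours $z,z'\in\Z^d$.
\item $Z:=\sum_{i\in I}\zeta(i)\le\sum_{i\in I}\zeta(i)^{1-\tau}\le CL$.
\item Any $i,i'\in I$ are joined by a path $\gamma$ in $I$ such that
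\[\sum_{z\in\gamma}\frac1{\zeta(z)}\le C\Bigl(|i-i'|+\frac{1+D(i)}{\zeta(i)}+\frac{1+D(i')}{\zeta(i')}\Bigr).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\sigma\le d$, the value $\zeta(i)$ depends only on $D(i)\wedge L^{1/2}$. Suppose that $i_j=0$ and $i'=i+(L-1)e_j$. By (G4), for large $m$,
\[D(i)\wedge L^{1/2}=|i-b_j^-|\wedge L^{1/2}=|i'-b_j^+|\wedge L^{1/2}=D(i')\wedge L^{1/2},\]
so $\zeta(i)=\zeta(i')$. Now add $e_j$ to $z$. The digits affected by a carry keep their value of $\zeta$. One further digit moves to a neighbour, which changes $\zeta$ by a factor at most $2^{2d+2}$.

(2) By the choice of $\tau$, the second sum is at most
\[\#T\sum_{z\in\Z^d}(1+|z|)^{-d-1}+L^{\alpha-\sigma(1-\tau)}\le CL.\]

(3) By Lemma \ref{qc}, $i$ is joined to a nearest point of $T$ in at most $CD(i)$ steps. On this path $D\le CD(i)$, and hence $\zeta\ge c\ze(i)$. Do the same for $i'$, and join the two endpoints inside $T$, where $\zeta=1$.
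\end{proof}

\subsection{Resistance and modulus}\label{S32}

Let $q_j^\pm=b_j^\pm/(L-1)$ be the fixed point of $F_{b_j^\pm}$, and let $V_0=\{q_j^\pm:1\le j\le d\}$. We call the points of $F_{n,w}(V_0)$ the \emph{ports} of $w\in I_n$, and denote the set of all of them by $V_n$. The sets $V_n$ increase, and their union $V_*$ is dense in $K$.

Since $q_j^+=q_j^-+e_j$, and these are interior points of faces, two distinct cells of $I_n$ share a port exactly when they are neighbours. Each $q\in V_0$ is a port of a single cell of $I_n$, all of whose digits equal the corresponding $b_j^\pm$.

For a function $u$ on $V_n$, define
\[E_0(u)=\frac12\sum_{x,y\in V_0}(u(x)-u(y))^2,\qquad E_n(u)=\sum_{w\in I_n}\zeta_n(w)E_0(u\circ F_{n,w}).\]
Then
\begin{equation}\label{Ess}
E_{k+n}(u)=\sum_{w\in I_k}\zeta_k(w)E_n(u\circ F_{k,w}).
\end{equation}
Let $\Res_n(x,y)=\sup\{|u(x)-u(y)|^2:E_n(u)\le1\}$. This is the effective resistance of a finite connected network, hence a metric on $V_n$ \cite[Chapter 2]{Ki01}. Put
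\[R_n=\max_{x,y\in V_0}\Res_n(x,y).\]
By \eqref{Ess},
\begin{equation}\label{ray}
\Res_{k+n}(F_{k,w}x,F_{k,w}y)\le\Res_n(x,y)/\zeta_k(w).
\end{equation}
Hence, if $\gamma$ is a path in $I$ and $x,y$ are ports of its first and last cells,
\begin{equation}\label{series}
\Res_{n+1}(x,y)\le R_n\sum_{z\in\gamma}1/\zeta(z).
\end{equation}

To treat all configurations of adjacent cells at once, we consider paths in the periodic set
\[\Omega_n=I_n+L^n\Z^d=\{z\in\Z^d:\ z^{(0)},\dots,z^{(n-1)}\in I\}.\]
Note that $\Omega_{n+1}\subset\Omega_n$. Functions $g:I_n\to[0,\infty)$ are always extended periodically to $\Omega_n$. We write
\[\|g\|_n^2=\sum_{z\in I_n}\zeta_n(z)g(z)^2,\qquad g(\gamma)=\sum_{z\in\gamma}g(z),\]
where the points of the path $\gamma$ are counted with multiplicity. Define the \emph{modulus}
\[M_n=\min\bigl\{\|g\|_n^2:\ g(\gamma)\ge1\text{ for every path }\gamma\text{ in }\Omega_n\text{ of diameter at least }3L^n\bigr\}.\]

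For $u$ on $V_n$, let $\osc u(z)$ be the oscillation of $u$ over the ports of $z$. Then $\|\osc u\|_n^2\asymp E_n(u)$. Moreover, if a path $\gamma$ in $I_n$ visits cells with ports $x$ and $y$, then
\begin{equation}\label{ug}
|u(x)-u(y)|\le(\osc u)(\gamma).
\end{equation}

\begin{lemma}[Refinement]\label{refine}
For every $a:I_k\to[0,\infty)$ and $n\ge0$, there is $h:I_{k+n}\to[0,\infty)$ with $\|h\|_{k+n}^2\le CM_n\|a\|_k^2$ such that
\[h(\gamma)\ge\sum_{w\in\{\lfloor z/L^n\rfloor:\,z\in\gamma\}}a(w)\]
for every path $\gamma$ in $\Omega_{k+n}$ of diameter at least $6L^n$.
\end{lemma}

\begin{proof}
Let $g$ be a minimizer for $M_n$, and put
\[h(z)=g(z)\sum_{w\in\Omega_k,\ |w-\lfloor z/L^n\rfloor|\le3}a(w).\]
The norm bound follows from Lemma \ref{coef}(1) and the identity $\zeta_{k+n}(L^nw+y)=\zeta_k(w)\zeta_n(y)$ for $y\in I_n$.

Let $z\in\gamma$ and $w=\lfloor z/L^n\rfloor$. Some subpath with an end at $z$ reaches distance $3L^n$ from $z$ and goes no farther. Its $g$-length is at least $1$, and the term $a(w)$ occurs in $h$ at each of its points. It remains to sum over $w$.
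\end{proof}

\begin{lemma}[Comparison of levels]\label{levels}
For all $n\ge0$:
\begin{enumerate}
\item $E_k(u)\le CR_nE_{k+n}(u)$ and $R_{k+n}\le CR_kR_n$ for $k\ge0$;
\item $R_k\le CM_nR_{k+n}$ for $k\ge1$;
\item $cLR_n\le R_{n+1}\le CLR_n$;
\item $M_n\le CLM_{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $E_0(u)\le CR_nE_n(u)$. The first claim follows from \eqref{Ess}, and it implies the second.

(2) Choose $x,x'\in V_0$ and $u$ on $V_k$ with $u(x')-u(x)=1$ and $E_k(u)=1/R_k$. Apply Lemma \ref{refine} to $a=\osc u$. A path $\gamma$ in $I_{k+n}$ from the cell of $x$ to the cell of $x'$ has diameter at least $cL^{k+n}\ge6L^n$. The cells of $I_k$ that it visits contain a self-avoiding path from the cell of $x$ to that of $x'$. So $h(\gamma)\ge1$ by \eqref{ug}.

Put $v(x)=0$. For any other $y\in V_{k+n}$, let $v(y)$ be the least $h$-length of a path in $I_{k+n}$ from the cell of $x$ to a cell with port $y$. Then $\osc v\le h$ and $v(x')\ge1$. Hence $1/R_{k+n}\le E_{k+n}(v)\le CM_n/R_k$.

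(3) The upper bound is \eqref{series} for a path in $T$. The constant function $1/L$ shows that $M_1\le Z/L^2\le C/L$, so the lower bound for $n\ge1$ follows from (2). The function $u(x)=x_1$ shows that
\begin{equation}\label{lin}
R_n\ge c(L^2/Z)^n ,
\end{equation}
which gives the lower bound for $n=0$.

(4) Let $g$ be a minimizer for $M_{n+1}$, and put $a(w)=\sum_{i\in T}g(Lw+i)$. Since $\zeta=1$ on $T$, the Cauchy--Schwarz inequality gives $\|a\|_n^2\le\#T\cdot M_{n+1}$. Let $\gamma$ be a path in $\Omega_n$ of diameter at least $3L^n$. The set $L\gamma+T\subset\Omega_{n+1}$ is connected, because $Lw+b_j^+\sim L(w+e_j)+b_j^-$. It therefore contains a self-avoiding path of diameter at least $3L^{n+1}$, and so $a(\gamma)\ge1$.
\end{proof}

Put $\kappa=\min\{\sigma/2,1/4\}$.

\begin{definition}[Good cell]
Let $n\ge1$. A cell $z\in\Omega_n$ is \emph{good} (at level $n$) if
\[\zeta_k(\lfloor z/L^{n-k}\rfloor)\ge L^{-\kappa k}\qquad\text{for all }1\le k\le n.\]
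\end{definition}

This property is periodic, and it holds if all $n$ digits lie in $T$. Since $\kappa<\sigma$, the leading digit $i=z^{(n-1)}$ of a good cell satisfies
\begin{equation}\label{lead}
1+D(i)\le1/\zeta(i)\le L^{1/4}.
\end{equation}

\begin{lemma}[Morrey-type inequality]\label{morrey}
There is a constant $C_1$ such that, if $x,x'$ are ports of good cells $z,z'\in I_n$, then
\[\Res_n(x,x')\le C_1\bigl(L^{-n}|z-z'|+L^{-1/2}\bigr)R_n .\]
\end{lemma}

\begin{proof}
Fix $q\in V_0$. For $1\le k\le n$, let $w_k=\lfloor z/L^{n-k}\rfloor$ and $y_k=F_{k,w_k}(q)$. By \eqref{series}, Lemma \ref{coef}(3) and Lemma \ref{levels}(3),
\[\Res_h(q,F_iq)\le CLR_{h-1}/\zeta(i)\le CR_h/\zeta(i)\qquad(h\ge1,\ i\in I).\]
Hence, by \eqref{ray} and Lemma \ref{levels}(3), for $1\le k<n$,
\[\Res_n(y_k,y_{k+1})\le\frac{CR_{n-k}}{\zeta_{k+1}(w_{k+1})}\le CL^{(k+1)/4}(C/L)^kR_n .\]
Likewise $\Res_n(y_n,x)\le R_0/\zeta_n(z)\le(CL^{-3/4})^nR_n$. Summing these bounds gives $\Res_n(y_1,x)\le CL^{-1/2}R_n$. The same holds for $x'$ and the corresponding point $y_1'$.

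The leading digits of $z$ and $z'$ are at distance at most $L^{1-n}|z-z'|+1$. So \eqref{series}, Lemma \ref{coef}(3) and \eqref{lead} give
\[\Res_n(y_1,y_1')\le C\bigl(L^{1-n}|z-z'|+L^{1/2}\bigr)R_{n-1}.\]
Since $R_{n-1}\le CR_n/L$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

\begin{proof}
We first fix two constants. Let $\delta=\min\{\ell^{-3},1/(192C_1)\}$. The image of $G$ in the torus $\R^d/\Z^d$ is a finite polygonal graph, hence a retract of a neighbourhood. So there are $\eta\in(0,\delta/8]$ and a continuous map
\begin{equation}\label{retr}
\Pi:\{x:\dist(x,G)\le4\eta\}\to G\qquad\text{with}\quad|\Pi(x)-x|\le\delta/8 .
\end{equation}
Neither $\delta$ nor $\eta$ depends on $m$, so we may assume that $6L^{-1/2}\le\eta$.

For $n\ge1$, call a path in $\Omega_n$ \emph{regular} if each of its subpaths of diameter at least $\eta L^n$ contains a good cell. The \emph{$j$-extent} of a path is the oscillation of the $j$-th coordinate on it.

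\smallskip
\textbf{Step 1. Regular paths follow the wire.} Let $\gamma$ be a regular path in $\Omega_n$ with $j$-extent at least $3L^n$. We claim:
\begin{enumerate}
\item[(a)] The $k$-extent of $\gamma$ is at least $\ell^{-3}L^n$ for every $k$.
\item[(b)] For each of the two arms of type $j$, some subpath of $\gamma$ has a translate by $L^n\Z^d$ that lies in $I_n$ and contains good cells $z,z'$ such that $L^{-n}z$ is within $\delta$ of $o$ and $L^{-n}z'$ is within $\delta$ of the tip of the arm.
\end{enumerate}

Scale $\gamma$ by $L^{-n}$ and view it as a polygonal curve, whose steps have length at most $\eta$. From any vertex, follow $\gamma$ in a suitable direction until the distance from that vertex first reaches $\eta$. By regularity we meet a good cell within distance $2\eta$. By \eqref{lead}, good cells lie within $(L^{1/4}+1)/L\le\eta$ of $G$. Thus the whole curve lies in the domain of $\Pi$.

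The $j$-extent of $\Pi\circ\gamma$ exceeds $2$. By (G3), $\Pi\circ\gamma$ runs through an entire edge of type $j$, and (a) follows from (G2) and \eqref{retr}.

For (b), let $J$ be the given arm with a final segment of length $\delta/2$ removed. Then $J$ is at distance at least $\delta/2$ from the boundary of $[0,1]^d$. The edge just found contains a translate of $J$. After translating $\gamma$, there is a subcurve whose image under $\Pi$ stays in $J$ and joins the two ends of $J$. Prolong this subcurve to the adjacent vertices. The resulting subpath stays within $\delta/8+\eta<\delta/2$ of $J$, so it lies in $I_n$.

Applying regularity at the two ends of this subpath, we find good cells on it within $\delta/8+3\eta\le\delta/2$ of the two ends of $J$. This proves (b).

\smallskip
\textbf{Step 2. Irregular paths have small modulus.} We claim that, for $n\ge1$, there is $h_n:I_n\to[0,\infty)$ such that
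\begin{equation}\label{bad}
h_n(\gamma)\ge1\ \text{ for every irregular path }\gamma\text{ in }\Omega_n,\qquad\|h_n\|_n^2\le CL^{-\kappa\tau}M_n .
\end{equation}

For $1\le k\le n$, define $a_k$ on $I_k$ by $a_k(w)=L^{-k}$ if $\zeta_k(w)<L^{-\kappa k}$, and $a_k(w)=0$ otherwise. By Lemma \ref{coef}(2),
\[\|a_k\|_k^2\le L^{-2k}L^{-\kappa\tau k}\sum_{w\in I_k}\zeta_k(w)^{1-\tau}\le(CL^{-1-\kappa\tau})^k .\]
Let $h_{n,k}$ be the function on $I_n$ obtained from $a_k$ by Lemma \ref{refine}. By Lemma \ref{levels}(4),
\[\|h_{n,k}\|_n^2\le CM_{n-k}\|a_k\|_k^2\le(CL^{-\kappa\tau})^kM_n .\]
Put $h_n=\eta^{-1}\sum_kh_{n,k}$. For large $m$, the norm bound in \eqref{bad} follows from the triangle inequality.

An irregular path has a subpath $\gamma$ of diameter at least $\eta L^n\ge6L^{n-1}$ with no good cell. Each point of $\gamma$ lies in a block $L^{n-k}w+I_{n-k}$ with $a_k(w)=L^{-k}$, for some $k$. One of the coordinates takes at least $\eta L^n$ values on $\gamma$, and it takes at most $L^{n-k}$ values on such a block. Therefore the sum of $a_k(w)$ over all $k$ and all blocks met by $\gamma$ is at least $\eta$. By Lemma \ref{refine}, $h_n(\gamma)\ge1$.

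\smallskip
\textbf{Step 3. The direction of largest resistance.} We claim that, for $n\ge1$, there are a direction $j=j(n)$ and $g_n:I_n\to[0,\infty)$ such that
\begin{equation}\label{dir}
\begin{gathered}
g_n(\gamma)\ge1\ \text{ for every path }\gamma\text{ in }\Omega_n\text{ with $j$-extent at least }3L^n,\\
\|g_n\|_n^2\le C/R_n+CL^{-\kappa\tau}M_n .
\end{gathered}
\end{equation}

Choose $u$ on $V_n$ with $E_n(u)=1/R_n$ whose values at two points of $V_0$ differ by $1$. Let $x_o$ be a port of the cell all of whose digits equal $Lo\in T$. For some $q=q_j^\pm$ we have $|u(q)-u(x_o)|\ge1/2$. This defines $j$ and singles out one arm of type $j$. The cells of $x_o$ and $q$ are good. After scaling, they lie within $2/L$ of $o$ and of the tip of this arm, respectively.

Put $g_n=4\osc u+h_n$. The norm bound is clear, and irregular paths are covered by \eqref{bad}. For a regular path $\gamma$, take $z,z'$ as in Step 1(b), with ports $x,x'$. By Lemma \ref{morrey},
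\[|u(x)-u(x_o)|^2\le3C_1\delta\le\tfrac1{64},\qquad|u(x')-u(q)|^2\le\tfrac1{64}.\]
Thus $|u(x)-u(x')|\ge1/4$. By \eqref{ug} and periodicity, $g_n(\gamma)\ge1$.

\smallskip
\textbf{Step 4. Absorption of the error.} Let $n\ge1$ and $j=j(n)$. Regard $g_n$ as a function on $\Omega_{n+1}\subset\Omega_n$. Then
\[\|g_n\|_{n+1}^2=Z\|g_n\|_n^2\le CL\|g_n\|_n^2 .\]

Let $\gamma$ be a path in $\Omega_{n+1}$ of diameter at least $3L^{n+1}$. If it is irregular at level $n+1$, then $h_{n+1}(\gamma)\ge1$. If it is regular, Step 1(a) shows that its $j$-extent is at least $\ell^{-3}L^{n+1}$. It then contains at least $cL$ disjoint subpaths with $j$-extent $3L^n$, so $g_n(\gamma)\ge cL$ by \eqref{dir}.

Hence $(cL)^{-1}g_n+h_{n+1}$ is a competitor for $M_{n+1}$. Using Lemma \ref{levels}(3) and (4), we obtain
\[M_{n+1}\le\frac CL\Bigl(\frac1{R_n}+L^{-\kappa\tau}M_n\Bigr)+CL^{-\kappa\tau}M_{n+1}\le\frac C{R_{n+1}}+CL^{-\kappa\tau}M_{n+1}.\]
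For large $m$ the last coefficient is at most $1/2$. Since also $M_0\le1$ and $M_1\le C/L$, we conclude that
\begin{equation}\label{MR}
M_nR_n\le C\qquad\text{for all }n\ge0.
\end{equation}

\smallskip
\textbf{Step 5. The exponent.} By \eqref{MR} and Lemma \ref{levels}(1) and (2),
\[cR_kR_n\le R_{k+n}\le CR_kR_n\qquad(k,n\ge1).\]
Fekete's lemma, applied to $CR_n$ and to $cR_n$, gives $R_n\asymp\rho^n$ with $\rho=\lim R_n^{1/n}$. Lemma \ref{levels}(3) gives $\rho\ge cL$, and \eqref{MR} gives the bound on $M_n$.
\end{proof}

\section{Spatially Inhomogeneous Scaling on Carpets}\label{S4}

Given $\theta\in(0,1)$, apply Section \ref{S3} with $\sigma=\alpha-1+\theta/2$ and put
\[s(i)=\frac1{\rho\,\zeta(i)}\qquad(i\in I).\]
This tuple satisfies $(\mathrm{AV})$ by Lemma \ref{coef}(1). For large $m$ we have $\rho>1$ and
\begin{equation}\label{sbound}
s(i)\le CL^{\sigma-1}\le L^{\alpha-2+\theta}.
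\end{equation}
We fix such an $m$. From now on, constants may depend on $m$ and on $\pi$.

Define $\beta$ by $L^\beta=\rho Z$. By \eqref{lin}, $\beta\ge2$. The tuple $\pi=\zeta/Z$ satisfies $s\pi\equiv L^{-\beta}$, so it is admissible.

\subsection{The self-similar form}\label{S41}

By Lemma \ref{levels}(1) and Proposition \ref{key},
\begin{equation}\label{mono}
\rho^kE_k(u)\le C\rho^nE_n(u)\qquad(k\le n).
\end{equation}
Let $\LIM$ be a Banach limit, that is, a positive, shift-invariant linear extension of the limit to all bounded sequences. Define
\[\Co=\Bigl\{f\in C(K):\sup_n\rho^nE_n(f)<\infty\Bigr\},\qquad\E(f)=\LIM_{n\to\infty}\rho^nE_n(f).\]
Then $\Co$ is an algebra containing the constants, and $\E$ is a quadratic form with $\E(1)=0$. Normal contractions preserve $\Co$ and do not increase $\E$. By \eqref{mono},
\begin{equation}\label{sup}
\E(f)\le\sup_n\rho^nE_n(f)\le C\E(f).
\end{equation}
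By \eqref{Ess}, a continuous function $f$ lies in $\Co$ if and only if $f\circ F_{n,w}\in\Co$ for all $w\in I_n$. In that case, shift invariance gives
\begin{equation}\label{ssn}
\E(f)=\sum_{w\in I_n}s_n(w)^{-1}\E(f\circ F_{n,w}).
\end{equation}

\begin{lemma}[Poincar\'e inequality on a cell]\label{pi}
Let $\pi$ be admissible and $q\in V_0$. For all $n$ and all $u$ on $V_n$,
\begin{equation}\label{dpi}
\sum_{w\in I_n}\pi_n(w)|u(F_{n,w}q)-u(q)|^2\le C\rho^nE_n(u).
\end{equation}
Consequently, $\int_K|f-f(q)|^2d\mu_\pi\le C\E(f)$ for all $f\in\Co$.
\end{lemma}

\begin{proof}
Let $\lambda=\max s\pi<1$, so that $\pi_k(w)\le\lambda^k\rho^k\zeta_k(w)$. The network on $V_1$ is connected, so
\[|u(F_{k,w}F_iq)-u(F_{k,w}q)|^2\le CE_1(u\circ F_{k,w}).\]
We telescope along the ancestors of each cell and use Minkowski's inequality. The square root of the left side of \eqref{dpi} is then at most
\[C\sum_{k<n}\Bigl(\sum_{w\in I_k}\pi_k(w)E_1(u\circ F_{k,w})\Bigr)^{1/2}\le C\sum_{k<n}\lambda^{k/2}\bigl(\rho^kE_{k+1}(u)\bigr)^{1/2}.\]
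Now \eqref{dpi} follows from \eqref{mono}. The last assertion follows on letting $n\to\infty$.
\end{proof}

We next show that $\Co$ is large enough. As in \cite{MS,PGSC}, we deduce this from H\"older estimates on an approximating space.

Let $I_\infty=\bigcup_nI_n$, an increasing union. For $z\in I_n$, the number $\zeta_\infty(z)=\zeta(0)^{-n}\zeta_n(z)$ does not depend on $n$. Let $\mathbb X$ be the \emph{cable system} obtained by joining neighbours in $I_\infty$ by unit segments. Give it the path metric, the measure $\nu$ with density $\zeta_\infty(z)$ on the segment $[z,z+e_j]$, and the strongly local regular Dirichlet form $\E_{\mathbb X}(f)=\int|f'|^2d\nu$.

For a function $v$ on $I_n$, put
\[\mathcal D_n(v)=\sum_{z,z'\in I_n,\ z\sim z'}\zeta_n(z)(v(z)-v(z'))^2 .\]
For $x\in V_n$, let $v^\flat(x)$ be the value of $v$ at one of the at most two cells with port $x$. By $(\mathrm{AV})$, for $q\in V_0$,
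\begin{equation}\label{flat}
E_n(v^\flat)+\sum_{z\in I_n}\zeta_n(z)|v(z)-v^\flat(F_{n,z}q)|^2\le C\mathcal D_n(v).
\end{equation}

\begin{lemma}\label{cable}
The measure $\nu$ is doubling, and $\nu(B(z,L^n))\asymp\zeta(0)^{-n}Z^n$ for $z\in I_n$. The form $\E_{\mathbb X}$ satisfies $(\mathrm{PI}^W)$ and $(\mathrm{cap}^W)$ with $W(x,r)=r^2\vee r^\beta$.
\end{lemma}

This is a translation of Proposition \ref{key} and Lemma \ref{pi}. The details are in Appendix \ref{B}.

\begin{proposition}\label{dense}
The algebra $\Co$ is dense in $C(K)$.
\end{proposition}

\begin{proof}
By the Stone--Weierstrass theorem, it suffices to separate two points $x\ne x'$. Choose cells $z_n,z_n'\in I_n$ containing them. Let $\varepsilon=|x-x'|/(4\Lambda)$, where $\Lambda$ is the constant in $(\mathrm{cap}^W)$ for $\mathbb X$. For large $n$, let $\phi_n$ be the cutoff function of the ball $B(z_n,\varepsilon L^n)\subset\mathbb X$. It vanishes on $B(z_n',\varepsilon L^n)$. By Lemma \ref{cable} and $L^\beta=\rho Z$,
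\[\E_{\mathbb X}(\phi_n)\le C\zeta(0)^{-n}\rho^{-n}.\]
Here and below, $C$ may depend on $x$ and $x'$ but not on $n$.

Proposition \ref{crit} applies to $\mathbb X$. Put $v_n=P_t\phi_n$ with $t=(\varepsilon'L^n)^\beta$ and $0<\varepsilon'<\varepsilon$. For large $n$, the near-diagonal lower bound and doubling give $v_n(z_n)\ge c_1$, where $c_1>0$ does not depend on $\varepsilon'$. Integrating the upper bound over dyadic annuli, we can fix $\varepsilon'$ so small that $v_n(z_n')\le c_1/2$ for all large $n$.

The semigroup does not increase energy, so $\mathcal D_n(v_n)\le C\rho^{-n}$. By \eqref{flat} and \eqref{mono}, the functions $u_n=v_n^\flat$ satisfy $\rho^kE_k(u_n)\le C$ for all $k\le n$. They take values in $[0,1]$, and by \eqref{hol} and Lemma \ref{qc},
\[|u_n(y)-u_n(y')|\le C(|y-y'|+L^{-n})^{\beta\vartheta}\qquad(y,y'\in V_n).\]
A subsequence converges pointwise on $V_*$, and its limit extends to a H\"older function $f$ on $K$. Then $\rho^kE_k(f)\le C$ for all $k$, so $f\in\Co$. The last display also gives $f(x)\ge c_1$ and $f(x')\le c_1/2$.
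\end{proof}

\subsection{Heat kernel estimates}\label{S42}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi$ be admissible, and write $\mu=\mu_\pi$ and $W=W_{s\pi}$.

\smallskip
\textbf{Step 1. Closability.} Let $f_k\in\Co$ be an $\E$-Cauchy sequence that tends to $0$ in $L^2(\mu)$. Let $x=F_{n,w}(q)\in V_*$, where $q\in V_0$ is the fixed point of $F_i$. Then $i\in T$, so $s(i)=1/\rho$. By Lemma \ref{pi} and \eqref{ssn}, for every $h\ge1$,
\[|f_k(x)|\le\|f_k\circ F_{n,w}\circ F_i^h\|_{L^2(\mu)}+C\bigl(s_n(w)\rho^{-h}\E(f_k)\bigr)^{1/2}.\]
Letting $k\to\infty$ and then $h\to\infty$, we see that $f_k\to0$ pointwise on $V_*$. By \eqref{sup}, for every $n$,
\[\rho^nE_n(f_k)=\lim_{l\to\infty}\rho^nE_n(f_k-f_l)\le C\limsup_{l\to\infty}\E(f_k-f_l).\]
Hence $\E(f_k)\to0$, and the form is closable.

By Proposition \ref{dense}, the closure is a regular Dirichlet form. If $f,g\in\Co$ and $g$ is constant near the support of $f$, then $E_n(f,g)=0$ for large $n$, so $\E(f,g)=0$. The closure is therefore strongly local; see \cite[Section 3.1]{FOT} for both facts. Identity \eqref{ss} extends from $\Co$ to $\F$ by density.

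\smallskip
\textbf{Step 2. The Poincar\'e inequality.} Apply \eqref{ssn} to the formula $\int g\,d\Gamma(f)=\E(f,fg)-\frac12\E(f^2,g)$. For $f\in\Co$ this gives
\begin{equation}\label{gam}
\Gamma(f)=\sum_{w\in I_n}s_n(w)^{-1}\,\Gamma(f\circ F_{n,w})\circ F_{n,w}^{-1}.
\end{equation}

Let $B=B(x,r)$ with $L^{-n-1}<r\le L^{-n}$ and $x\in K_{n,w}$. The cells meeting $B$ satisfy $|w'-w|\le1$, so they are joined to $w$ by paths of at most $C_0$ steps. Consecutive cells share a port. By \eqref{sup}, the oscillation of $f$ over the ports of $w'$ is at most $C\E(f\circ F_{n,w'})^{1/2}$. Lemma \ref{pi}, $(\mathrm{AV})$ and \eqref{gam} now give, for $q\in V_0$ and a suitable $\Lambda$,
\begin{align*}
\int_B|f-f(F_{n,w}q)|^2d\mu&\le C\pi_n(w)\sum_{|w'-w|\le C_0}\E(f\circ F_{n,w'})\\
&\le C\pi_n(w)s_n(w)\,\Gamma(f)(\Lambda B).
\end{align*}
Since $\pi_n(w)s_n(w)\asymp W(x,r)$, this proves $(\mathrm{PI}^W)$ for $f\in\Co$ and $r\le1$. For $r>1$ we use Lemma \ref{pi} directly. The inequality extends to $\F$ by density.

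\smallskip
\textbf{Step 3. The capacity bound.} Call $\{v\in\Z^d:|v|\le1,\ w+v\in I_n\}$ the \emph{pattern} of $w\in I_n$. There are finitely many patterns. For each one that occurs, fix a cell $w_0\in I_{n_0}$ having it. By Proposition \ref{dense} and truncation, there is $\phi_0\in\Co$ with values in $[0,1]$ that equals $1$ on $K_{n_0,w_0}$ and vanishes at distance at least $L^{-n_0}/2$ from the cube $F_{n_0,w_0}([0,1]^d)$.

For any $w\in I_n$ with the same pattern, define $\phi_w$ by
\[\phi_w\circ F_{n,w+v}=\phi_0\circ F_{n_0,w_0+v}\]
for $v$ in the pattern, and by $\phi_w=0$ on all other cells. This function is continuous and equals $1$ on $K_{n,w}$. By \eqref{ssn} and $(\mathrm{AV})$, we have $\phi_w\in\Co$ and $\E(\phi_w)\le C/s_n(w)$.

For $B$ as in Step 2, take the maximum of $\phi_{w'}$ over $|w'-w|\le1$. By \eqref{vol}, its energy is at most $C/s_n(w)\asymp V(x,r)/W(x,r)$. For $r>1$ take $\phi=1$. This proves $(\mathrm{cap}^W)$, and Proposition \ref{crit} gives $(\mathrm{UE}^W)$ and $(\mathrm{NLE}^W)$.

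\smallskip
\textbf{Step 4. The special cases.} Part i) follows from \eqref{sbound}, since $s(i)L^{-\alpha}\le L^{\theta-2}<1$.

In part ii) we have $\pi=\zeta/Z$ and $W(x,r)\asymp r^\beta$. The upper bound is thus contained in Proposition \ref{crit}. By Lemma \ref{qc}, any $x,y\in K$ are joined by arbitrarily fine chains of total length at most $C|x-y|$, so $K$ satisfies the chain condition. The lower bound follows from $(\mathrm{NLE}^W)$ by the standard chaining argument; see \cite[proof of Theorem 6.5]{GT}.

In part iii) we have $\max s<1$ by \eqref{sbound}. For $f\in\Co$, \eqref{sup} and \eqref{ssn} give
\[|f(F_{k,w}F_iq)-f(F_{k,w}q)|^2\le Cs_k(w)\E(f).\]
Summing a geometric series, we find that the oscillation of $f$ on $K_{n,w}$ is at most $C(s_n(w)\E(f))^{1/2}$. Hence convergence in $\F$ implies uniform convergence, and $\F=\Co$ by \eqref{sup}.

Finally, let $x\in K_{n,w}$ and $L^{-n-1}<|x-y|\le L^{-n}$. The oscillation bound along a path given by Lemma \ref{qc} yields $\Res(x,y)\le Cs_n(w)$. The function from Step 3 for a cell of level $n+2$ containing $x$ vanishes at $y$. It yields $\Res(x,y)\ge cs_n(w)$.
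\end{proof}

\subsection{Spatial inhomogeneity of $W$ and its necessity}

\begin{remark}
For the Hausdorff measure, put $\beta^*=\alpha+\log_L\rho$. Since $\zeta=1$ on $T$ and $\zeta(0)=L^{-\sigma}$, we have for $r\le1$
\[W(q,r)\asymp r^{\beta^*}\quad(q\in V_0),\qquad W(0,r)\asymp r^{\beta^*-\sigma}.\]
By self-similarity, both exponents occur in every open subset of $K$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{neg}]
Conditions (C1) and (C3) are clear. Of any two consecutive rows of $S$ one is full, so (C2) follows from Remark \ref{plane}.

Suppose that a form satisfies both bounds with $W(x,r)=\Psi(r)$. By Proposition \ref{crit}, it satisfies $(\mathrm{PI}^W)$ and $(\mathrm{cap}^W)$. Take $m=1$ and put $k_n=9^{-\alpha n}/\Psi(9^{-n})$. We estimate $k_n$ in two ways.

\smallskip
\textbf{Step 1. The horizontal direction.} By regularity, there is $f\in\F$ with $f=0$ on $\{x_1\le1/3\}$ and $f=1$ on $\{x_1\ge2/3\}$. Let $\bar f(w)$ be its mean on $K_{n,w}$. The Poincar\'e inequality and the bounded overlap of balls give
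\[k_n\sum_{w\sim w'}|\bar f(w)-\bar f(w')|^2\le C\E(f).\]
The set $I_n$ has $5^n$ full rows. By the Cauchy--Schwarz inequality, each contributes at least $9^{-n}$ to the sum. Thus $k_n\le C(9/5)^n$.

\smallskip
\textbf{Step 2. The vertical direction.} Call a row of $I_n$ \emph{thin} if all $n$ digits of its height are odd. There are $4^n$ thin rows, each with $2^n$ cells. Let $u(w)$ be $4^{-n}$ times the number of thin rows of height at most $w_2$.

By $(\mathrm{cap}^W)$, there are cutoff functions $\phi_w$ equal to $1$ on $K_{n,w}$, supported within distance $C9^{-n}$ of it, with $\E(\phi_w)\le Ck_n$. Put
\[f_n=\sum_wu(w)\phi_w\Big/\sum_w\phi_w .\]
The denominator is at least $1$, and only boundedly many terms are non-zero near each cell. The chain rule therefore gives
\[\Gamma(f_n)(K_{n,w})\le Ck_n\max_{w'\in I_n,\ |w'-w|\le C}|u(w')-u(w)|^2\le Ck_n16^{-n}.\]
By Lemma \ref{qc}, the maximum vanishes unless $w$ is within bounded distance of one of the $8^n$ cells in thin rows. Hence $\E(f_n)\le Ck_n2^{-n}$.

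For large $n$, we have $f_n=0$ on $\{x_2\le1/10\}$ and $f_n=1$ on $\{x_2\ge9/10\}$. The Poincar\'e inequality on $K$ then gives $\E(f_n)\ge c$. So $k_n\ge c2^n$, which contradicts Step 1.
\end{proof}

\appendix
\section{Proof Details in Section \ref{S2}}\label{A}

We use the following result of Eriksson-Bique \cite[Theorem 1.1]{EB}; see \cite[Section 4]{KM} for the definitions. It does not require the metric to be geodesic.

\medskip
\noindent\emph{Let $\mu$ be doubling, let $(\E,\F)$ be strongly local and regular, and let $W(x,r)=r^b$ with $b\ge2$. Then the following are equivalent:
\begin{enumerate}
\item[a)] $(\mathrm{PI}^W)$ for some $\Lambda$, together with $(\mathrm{cap}^W)$ for $\Lambda=2$;
\item[b)] $(\mathrm{UE}^W)$ with exponent $b$, together with $(\mathrm{NLE}^W)$;
\item[c)] the parabolic Harnack inequality with scaling $r^b$.
\end{enumerate}}
\medskip

Continuity of the heat kernel and \eqref{hol} are standard consequences of c); see \cite{BGK}. The change of metric below follows \cite{Ki12,BM}.

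\begin{proof}[Proof of Proposition \ref{crit}]
In a), any $\Lambda$ may be allowed in $(\mathrm{cap}^W)$. Indeed, cover $B(x,r)$ by boundedly many balls of radius $r/\Lambda$ centred in it, and take the maximum of their cutoff functions. This settles the case $W\asymp r^\beta$ with $b=\beta$.

In general, put $Q(x,y)=W(x,\dd(x,y))+W(y,\dd(x,y))$. By \eqref{sc}, the two terms are comparable and
\[Q(x,z)\le C\bigl(Q(x,y)+Q(y,z)\bigr).\]
By \cite[Proposition 14.5]{He}, for every sufficiently large $b$ there is a metric $\dd'$ with $(\dd')^b\asymp Q$. If $u^b=W(x,r)$, then
\[B_{\dd'}(x,cu)\subset B(x,r)\subset B_{\dd'}(x,Cu).\]
By \eqref{sc}, bounded ratios of $r$ correspond to bounded ratios of $u$, and conversely.

Thus $\dd'$ defines the same topology, its closed balls are compact, and $\mu$ is doubling for it. Each of the four conditions for $(\dd,W)$ is equivalent to the same condition for $(\dd',r^b)$, and the same is true of \eqref{hol}. Since $(\mathrm{UE}^W)$ persists when its exponent is increased, the quoted theorem gives both implications.
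\end{proof}

\section{Estimates on the Cable System}\label{B}

\begin{proof}[Proof of Lemma \ref{cable}]
The degrees in $\mathbb X$ are bounded, and adjacent segments have comparable densities. So all assertions are elementary for radii $r\le1$. By Lemma \ref{qc}, the path metric on $I_\infty$ is comparable to the maximum norm.

Let $B$ be a ball of radius $r$ with $L^n\le r<L^{n+1}$, $n\ge0$. The set $I_\infty$ is partitioned into the blocks $Q=L^nw+I_n$, $w\in I_\infty$. On such a block,
\[\zeta_\infty(L^nw+y)=A_Q\,\zeta_n(y),\qquad A_Q=\zeta(0)^{-n}\zeta_\infty(w).\]
So $Q$ has total weight $A_QZ^n$. By Lemma \ref{coef}(1), this is comparable to the weight of every nearby block. It is also comparable to the weight of each of its sub-blocks of the next level. Hence
\begin{equation}\label{cvol}
\nu(B)\asymp A_QZ^n
\end{equation}
for any block $Q$ within distance $Cr$ of $B$. This proves the assertions about $\nu$.

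\smallskip
\textbf{Step 1. The Poincar\'e inequality.} For $q\in V_0$, let $z_q\in I_n$ be the cell with port $q$. By \eqref{flat} and \eqref{dpi} with $\pi=\zeta/Z$,
\begin{equation}\label{bpi}
\sum_{z\in I_n}\zeta_n(z)|v(z)-v(z_q)|^2\le CL^{n\beta}\mathcal D_n(v)\qquad\text{for every }q\in V_0.
\end{equation}
In particular, $Z^n|v(z_q)-v(z_{q'})|^2\le CL^{n\beta}\mathcal D_n(v)$ for $q,q'\in V_0$.

Consider two blocks $Q=L^nw+I_n$ and $L^n(w+e_j)+I_n$. They are linked by the segment from $L^nw+z_{q_j^+}$ to $L^n(w+e_j)+z_{q_j^-}$. This segment has density $A_Q$, because $\zeta_n(z_q)=1$. Since $Z^n\le L^{n\beta}$, the squared increment of $f$ along it, multiplied by $A_QZ^n$, is at most $L^{n\beta}$ times the energy of $f$ on the segment.

The endpoints of the segments meeting $B$ lie in boundedly many blocks. By Lemma \ref{qc}, these blocks are connected by chains of neighbouring blocks of bounded length. Adding the above inequalities along the chains, we obtain a constant $a$ such that
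\[\sum_z\zeta_\infty(z)|f(z)-a|^2\le CL^{n\beta}\int_{\Lambda B}|f'|^2d\nu,\]
where the sum is over those endpoints. The one-dimensional Poincar\'e inequality on each segment now gives $(\mathrm{PI}^W)$.

\smallskip
\textbf{Step 2. The capacity bound.} Let $g$ be a minimizer for $M_n$. It is defined on $\Omega_n\supset I_\infty$. Let $z_0$ be a vertex nearest to the centre of $B$, and put
\[U=\{z\in I_\infty:\ |z-z_0|\ge r+5L^n\}.\]
Let $\phi=0$ on $U$. At any other vertex $z$, let $\phi(z)=1\wedge\inf_\gamma g(\gamma)$, where $\gamma$ runs over the paths in $I_\infty$ from $z$ to $U$. Extend $\phi$ linearly to the segments.

By the definition of $M_n$, we have $\phi(z)=1$ when $|z-z_0|\le r+2L^n$. So $\phi=1$ on $B$, and $\phi=0$ outside $\Lambda B$ for a suitable $\Lambda$. For neighbours, $|\phi(z)-\phi(z')|\le g(z)+g(z')$. Only boundedly many blocks contribute to the energy. By Proposition \ref{key} and \eqref{cvol},
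\[\E_{\mathbb X}(\phi)\le CA_QM_n\le CA_Q\rho^{-n}\le C\nu(B)\,r^{-\beta}.\qedhere\]
\end{proof}

\end{document}
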